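\documentclass[11pt]{article}
\usepackage{a4wide}
\usepackage{amsthm, amssymb, amsmath}
\newtheorem{Lem}{Lemma}
\newtheorem{theorem}{Theorem}
\newcommand{\err}{\operatorname{err}}

\title{Deterministic Approximate Distance Oracles\\ with Near-Linear Preprocessing Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\maketitle
\begin{abstract}
Let $G$ be an undirected graph with $n$ vertices, $m$ edges, and non-negative edge weights, and let $4\leq k\leq\log n$. We give a \emph{deterministic} algorithm that builds a $(2k-1)$-approximate distance oracle for $G$ of size $O(kn^{1+1/k})$ and query time $O(\log k)$ in $O(k^2m+n^{1+\gamma(k)/k})$ time, where $\gamma(k)=2^{O(\sqrt{\log k\log\log k})}=k^{o(1)}$. Earlier deterministic constructions take at least $mn^{1/k}$ time, and the randomized ones of Wulff-Nilsen and of Kadria and Roditty have an additive term $n^{1+\Theta(1/\sqrt k)}$. We also give deterministic constructions with explicit exponents for fixed $k$. Stretch $5$ is obtained in $O(m+n^{11/6+\epsilon})$ time, where the best additive term had been quadratic, and the constant $c$ in the term $n^{1+c/\sqrt k}$ drops from $2\sqrt2$ to $\sqrt2+o(1)$.
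\end{abstract}
\newpage

\section{Introduction}\label{sec:Intro}
Many applications ask for a large number of distances in one fixed graph. Searching the graph anew for each pair is slow, while a table of all distances needs quadratic space. If some error is acceptable, a much smaller structure can answer each query almost immediately. This paper is about how quickly such a structure can be built without using randomness.

\subsection{Approximate distances}
An estimate has \emph{stretch} $\delta$ if it lies between the true distance and $\delta$ times that distance. For an undirected graph with $n$ vertices and $m$ edges, Thorup and Zwick~\cite{TZ} gave an \emph{approximate distance oracle} with stretch $2k-1$, size $O(kn^{1+1/k})$, and query time $O(k)$, built in $O(kmn^{1/k})$ expected time. Under the girth conjecture of Erd\H{o}s~\cite{Erdos}, the exponent of the size cannot be lowered. Roditty, Thorup, and Zwick~\cite{RTZ} made the construction deterministic at the price of a logarithmic factor, which Yan~\cite{Yan} later removed.

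The faster constructions for dense graphs are randomized. Baswana and Kavitha~\cite{BK} achieved quadratic time. Wulff-Nilsen~\cite{WN12} achieved $O(\sqrt km+kn^{1+c/\sqrt k})$, with $c$ approaching $2\sqrt6$ for large $k$, and suggested that his oracles could be derandomized. Kadria and Roditty~\cite{KR} asked for the smallest $f(k)$ such that $\tilde O(m+n^{1+f(k)})$ time suffices. They showed that $f(k)\leq2\sqrt2/\sqrt k$ and $f(k)\leq\frac12+\frac3{4k-6}$. Neither bound is below $1$ for $k=3$.

\subsection{Contributions of this paper}
Our main result (Theorem~\ref{Thm:Main}) is a deterministic construction with running time $O(k^2m+n^{1+\gamma(k)/k})$, where $\gamma(k)=k^{o(1)}$. It derandomizes the main theorem of~\cite{WN12} and at the same time lowers its exponent from $O(k^{-1/2})$ to $k^{-1+o(1)}$. The size of the oracle makes $1/k$ the natural limit for this exponent. The price is a factor $k^2$ on $m$ in place of $\sqrt k$. For constant $k$, preprocessing is linear once $m\geq n^{1+\gamma(k)/k}$.

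The constant hidden in $\gamma$ is very large, so we also give two deterministic constructions with explicit exponents. The first (Theorem~\ref{Thm:Small}) is below $\frac12+\frac3{4k-6}$ for every $k\geq3$; it gives $5/6+\epsilon$ for stretch $5$ and $3/4+\epsilon$ for stretch $7$. The second (Theorem~\ref{Thm:Moderate}) has exponent $(\sqrt2+o(1))/\sqrt k$. Table~\ref{tab:Oracles} compares the bounds.

Two difficulties stand in the way of the main result. Building an oracle on top of a spanner multiplies two stretch factors, and this is the source of the $\sqrt k$. The usual derandomization lists, for every vertex, the nearest centers that the next level must hit, and this already costs $mn^{1/k}$. Our algorithm instead keeps short lists at the centers of a hierarchy, with longer lists at higher levels. The edges only supply initial entries. All further entries come from concatenating two existing ones, and each new level is a hitting set for the lists found so far. Most of the work lies in showing that the lists never lose an entry that is needed.

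\begin{table}
\caption{Constructions of $(2k-1)$-approximate distance oracles of size $\tilde O(n^{1+1/k})$. Bounds with $\epsilon$ are for fixed $k$ and $\epsilon>0$, and $t=\lfloor\sqrt{2k-4}-3/2\rfloor$.}\label{tab:Oracles}
\begin{center}
\begin{tabular}{|c|c|c|c|}
\hline
Range & Preprocessing time & Deterministic & Reference\\
\hline
$k\geq1$ & $\tilde O(mn^{1/k})$ & yes & \cite{TZ,RTZ,Yan}\\
$k\geq1$ & $O(\sqrt km+kn^{1+c/\sqrt k})$ & no & \cite{WN12}\\
$k\geq3$ & $\tilde O(m+n^{3/2+3/(4k-6)})$ & no & \cite{KR}\\
$k\geq3$ & $\tilde O(m+n^{1+2\sqrt2/\sqrt k})$ & no & \cite{KR}\\
\hline
$k=3$ & $O(m+n^{11/6+\epsilon})$ & yes & this paper\\
$k=4$ & $O(m+n^{7/4+\epsilon})$ & yes & this paper\\
$k\geq5$ & $O(m+n^{1+\frac{k-2}{2k-3}+\frac1{k-1}+\epsilon})$ & yes & this paper\\
$k\geq13$ & $O(m+n^{1+2/t+\epsilon})$ & yes & this paper\\
$k\geq4$ & $O(k^2m+n^{1+k^{-1+o(1)}})$ & yes & this paper\\
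\hline
\end{tabular}
\end{center}
\end{table}

\subsection{Related work}
The query time of the Thorup-Zwick oracle was reduced to $O(\log k)$ by Wulff-Nilsen~\cite{WN13} and to $O(1)$ by Chechik~\cite{Chechik14}, who also reduced the size to $O(n^{1+1/k})$~\cite{Chechik15}. The product of two stretch factors also appears when the query pairs are given in advance: the algorithms of~\cite{DJVW,KRV} that run in $\tilde O(m+n^{1+2/k})$ time have stretch quadratic in $k$.

We borrow several ideas. Treating close and far pairs separately is the framework of~\cite{WN12}, which builds on~\cite{BK}. Section~\ref{sec:Small} uses the clustering of Baswana and Sen~\cite{BS} and the sequence of source-restricted oracles of~\cite{KR}. Replacing samples by greedy hitting sets follows~\cite{RTZ}. Lemma~\ref{Lem:Subemulator} is the subemulator of Andoni, Stein, and Zhong~\cite{ASZ}. The way we trade the level of a center against its distance resembles the shifted distances of Miller, Peng, and Xu~\cite{MPX}.

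Section~\ref{sec:Prelim} collects notation and tools. Section~\ref{sec:Small} contains the two explicit constructions and Section~\ref{sec:Main} the main result. Section~\ref{sec:Concl} discusses what remains open.

\section{Definitions, Notation, and Toolbox}\label{sec:Prelim}
We assume that $G=(V,E)$ is simple and connected and that its weights $w(y,y')$ are positive; edges of weight zero can be contracted. Distances are written $d_G(u,v)$, or $d(u,v)$ when the graph is clear. For $S\subseteq V$, let $p_S(u)$ be a vertex of $S$ nearest to $u$ and let $h_S(u)=d(u,S)$, which is $\infty$ if $S$ is empty. One run of Dijkstra's algorithm finds these for all $u$ in $O(m+n\log n)$ time. For sets $A_0,A_1,\ldots$ we abbreviate them to $p_i(u)$ and $h_i(u)$.

In every auxiliary graph, an edge weighs at least the distance in $G$ between its endpoints, so no estimate is ever too small. If an auxiliary graph on $V$ is disconnected, we add a spanning tree of $G$ to it. Arithmetic on weights takes constant time. Look-up tables are deterministic dictionaries with linear size, constant query time, and $O(s\log s)$ construction time for $s$ keys~\cite{HMP}. The notation $\tilde O$ hides powers of $\log n$.

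\begin{Lem}\label{Lem:Hit}
Given $s\geq1$ subsets of a set $U$, each with at least $K$ elements, a set of size at most $(1+\ln s)|U|/K$ meeting all of them can be found in linear time.
\end{Lem}
\begin{proof}
Repeatedly pick an element that lies in the most sets not yet met. Each pick removes at least a fraction $K/|U|$ of these sets.
\end{proof}

The next lemma is the deterministic source-restricted oracle of~\cite{RTZ}. The bound for $u\notin A$ was observed in~\cite{KR}. It holds because the Thorup-Zwick query starts at a center at distance $h_A(u)$, and this distance grows by at most $d(u,v)$ in each of at most $\kappa-1$ steps. The last sentence comes from applying the query algorithm of~\cite{WN13} to the same bunches.

\begin{Lem}\label{Lem:RTZ}
Let $\emptyset\neq A\subseteq V$ and $1\leq\kappa\leq\log n$. An oracle of size $O(\kappa n|A|^{1/\kappa})$ can be built deterministically in $\tilde O(m|A|^{1/\kappa})$ time which, given $u,v\in V$, returns in $O(\kappa)$ time an estimate of at most $2h_A(u)+(2\kappa-1)d(u,v)$. A query reads only the pivots and bunches of $u$ and $v$, and these take $\tilde O(|A|^{1/\kappa})$ space per vertex. If $A=V$, stretch $2\kappa-1$ is obtained with query time $O(\log\kappa)$.
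\end{Lem}

\begin{Lem}\label{Lem:Light}
For $0<x<1$, we can find in $O(m)+\tilde O(n^{1+x})$ time a subgraph $G_x$ with $\tilde O(n^{1+x})$ edges and a set $S=S_x$ with $|S|\leq n^{1-x}$ such that every edge $yy'$ outside $G_x$ has weight $w\geq\max\{h_S(y),h_S(y')\}$. If such an edge lies on a shortest path from $u$ to $v$, then
\begin{equation}\label{eq:heavy}
h_S(u),h_S(v)\leq d(u,v)\quad\text{and}\quad h_S(u)+h_S(v)\leq d(u,v)+w.
\end{equation}
\end{Lem}
\begin{proof}
Put the $K=\lceil n^x(1+\ln n)\rceil$ lightest edges of each vertex into $G_x$. By Lemma~\ref{Lem:Hit}, choose $S$ to contain an opposite endpoint of one of these edges for every vertex of degree at least $K$. This gives the first claim. If $y$ precedes $y'$ on the path, then $h_S(u)\leq d(u,y)+w$ and $h_S(v)\leq d(y',v)+w$, which gives~(\ref{eq:heavy}).
\end{proof}

\section{Oracles for Small and Moderate $k$}\label{sec:Small}
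In this section $k\geq3$ and a small $\epsilon>0$ are constants. The construction has parameters $x>1/k$ and $r$, which we fix in Section~\ref{subsec:SmallTime}. We write $S=S_x$. If $S$ is empty then $G_x=G$, and the parts that refer to $S$ are omitted.

\subsection{Preprocessing}\label{subsec:SmallPre}
Pick $1/k=x_0<x_1<\cdots<x_T=x$ with gaps at most $\epsilon/2$ and $T=O(1/\epsilon)$. Let $\mathcal O_0$ be the oracle of Lemma~\ref{Lem:RTZ} for $G_{x_0}$ with $A=V$ and $\kappa=k$. For $i\geq1$ with $A=S_{x_{i-1}}$ non-empty, add to $G_{x_i}$ an edge of weight $h_A(y)$ from each vertex $y$ to $p_A(y)$. Let $\mathcal O_i$ be the oracle for this graph with source set $A$ and $\kappa=k-1$.

Next we build a sparse graph $H$ on $V$, given an integer $\tau$ with $\tau r\geq1$. Start by joining each $y$ to $p_S(y)$ with weight $h_S(y)$. Let $A_0=V$ and $\Delta=\lceil2n^r(1+\ln n)\rceil$. For $i=0,\ldots,\tau-1$, as long as $A_i\neq\emptyset$, do the following.

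Each neighbor $y'$ of a vertex $y$ gives $y$ the candidate $p_i(y')$ with value $w(y,y')+h_i(y')$. A repeated candidate retains its smallest value. The vertex $y$ keeps its $\Delta$ candidates of smallest value, or all of them if there are fewer. In $H$, we join $y$ to each kept candidate, with its value as weight, and to $p_i(y)$, with weight $h_i(y)$. Then $A_{i+1}$ is a hitting set for the kept sets of size $\Delta$.

By Lemma~\ref{Lem:Hit}, $|A_{i+1}|\leq n^{-r}|A_i|$. Hence $|A_i|\leq n^{1-ir}$, and at level $\tau-1$ every candidate is kept. We also use a \emph{seeded} version, for $\tau\geq3$ and $x+(\tau-2)r\geq1$, in which $S$ is added to $A_2$ and the process continues from there. Then $|A_{\tau-1}|\leq2n^r$, so again every candidate is kept at the last level. In both versions $H$ has $\tilde O(n^{1+r})$ edges and is built in $O(m)+\tilde O(n^{1+r})$ time.

\begin{Lem}\label{Lem:H}
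Each edge $yy'$ of weight $w$ has a \emph{level} $i\leq\tau-1$ such that one endpoint is within distance $iw$ of $A_i$ and $d_H(y,y')\leq(2i+1)w$. In the seeded version, if $w\geq h_S(y')$ then $d_H(y,y')\leq(2\tau-3)w$.
\end{Lem}
\begin{proof}
If $y$ keeps $p_i(y')$, then $d_H(y,y')\leq w+2h_i(y')$. Otherwise $A_{i+1}$ contains a candidate of no larger value, so $h_{i+1}(y)\leq h_i(y')+w$, and we continue at level $i+1$ with the endpoints exchanged. Starting from $h_0(y')=0$ proves the first claim. Starting from $h_2(y')\leq w$ proves the second.
\end{proof}

We take $\tau=k-1$ and use the seeded version when $k\geq4$. We run Dijkstra's algorithm in $H$ from every vertex of $S$. For $k=3$ we store $d_H$ on $S\times V$, and for $k\geq4$ we store it on $S\times S$.

\subsection{Answering a distance query}
Given $u$ and $v$, we query every $\mathcal O_i$. We also form one further estimate, which is $h_S(u)+d_H(p_S(u),v)$ if $k=3$ and $h_S(u)+d_H(p_S(u),p_S(v))+h_S(v)$ if $k\geq4$. The answer is the minimum.

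\subsection{Bounding stretch}
Let $P$ be a shortest path from $u$ to $v$, of length $d$. Suppose first that $P$ lies in some $G_{x_i}$, and take the smallest such $i$. If $i=0$, then $\mathcal O_0$ has stretch $2k-1$. If $i\geq1$, then $u$ is within distance $d$ of $S_{x_{i-1}}$ by~(\ref{eq:heavy}), so $\mathcal O_i$ returns at most $2d+(2k-3)d$.

Otherwise $P$ has an edge outside $G_x$, of weight $w$ say. For $k=3$, the further estimate is at most $2h_S(u)+3d\leq5d$. For $k\geq4$, Lemma~\ref{Lem:H} gives $d_H(u,v)\leq(2k-3)(d-w)+(2k-5)w$. By~(\ref{eq:heavy}), the further estimate is at most
\[
2(h_S(u)+h_S(v))+d_H(u,v)\leq2(d+w)+(2k-3)d-2w=(2k-1)d.
\]

\subsection{Running time}\label{subsec:SmallTime}
Since $x_{i-1}\geq1/k$, every $\mathcal O_i$ has size $O(n^{1+1/k})$. Apart from $O(m)$, the total time is $\tilde O(n^{1+f+\epsilon/2})$, where
\[
f=\max\Big\{\frac2k,\ x+\frac{1-x}{k-1},\ 1-x+r\Big\}.
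\]
The three terms account for $\mathcal O_0$, the other $\mathcal O_i$, and the searches in $H$. We choose $(x,r)=(\frac23,\frac12)$ for $k=3$, $(x,r)=(\frac58,\frac38)$ for $k=4$, and $(x,r)=(\frac{k-1}{2k-3},\frac1{k-1})$ for $k\geq5$. These choices satisfy the conditions of Section~\ref{subsec:SmallPre} and make the last two terms equal. The stored table has at most $n^{4/3}$ entries for $k=3$ and at most $n$ entries otherwise.

\begin{theorem}\label{Thm:Small}
Fix $k\geq3$ and $\epsilon>0$. A $(2k-1)$-approximate distance oracle of size $O(n^{1+1/k})$ with constant query time can be built deterministically in $O(m+n^{1+f+\epsilon})$ time, where $f=5/6$ for $k=3$, $f=3/4$ for $k=4$, and $f=\frac{k-2}{2k-3}+\frac1{k-1}$ for $k\geq5$.
\end{theorem}

For larger $k$ it pays to replace the table by oracles on $H$. The gain over~\cite{WN12,KR} comes from the following observation. A path that is stretched a lot in $H$ has an edge of high level, so it passes near a small set $A_i$, and an oracle with source set $A_i$ needs few levels.

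\begin{theorem}\label{Thm:Moderate}
Fix $k\geq13$ and $\epsilon>0$, and let $t=\lfloor\sqrt{2k-4}-3/2\rfloor$. A $(2k-1)$-approximate distance oracle of size $O(n^{1+1/k})$ with constant query time can be built deterministically in $O(m+n^{1+2/t+\epsilon})$ time.
\end{theorem}
\begin{proof}
Let $x=1/t+\epsilon/2$. The oracle of Lemma~\ref{Lem:RTZ} for $G_x$, with $A=V$ and $\kappa=k$, handles all pairs with a shortest path in $G_x$. Build the unseeded $H$ with $r=1/t$ and $\tau=t$. For each $i<t$ with $A_i\neq\emptyset$, apply Lemma~\ref{Lem:RTZ} to $H$ with $A=A_i$ and $\kappa=t-i$, and keep only the data of the vertices of $S$. As $|A_i|^{1/\kappa}\leq n^{1/t}$, this takes $\tilde O(n^{1+2/t})$ time and $O(n)$ space. A query asks each of these oracles about $u'=p_S(u)$ and $v'=p_S(v)$ and adds $h_S(u)+h_S(v)$.

Consider a shortest path of length $d$ that leaves $G_x$, and let $i$ be the largest level of its edges. By~(\ref{eq:heavy}) and Lemma~\ref{Lem:H}, $d_H(u',v')\leq(2i+3)d$ and $d_H(u',A_i)\leq(i+2)d$. The $i$th oracle therefore yields stretch at most
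\[
2+2(i+2)+(2(t-i)-1)(2i+3)=3+(2t-2i)(2i+3)\leq3+(t+3/2)^2\leq2k-1.\qedhere
\]
\end{proof}

\section{Near-Linear Time Oracle}\label{sec:Main}
We first build an oracle with a parameter $\Lambda\geq4$ whose stretch is $\Lambda^{1+o(1)}$ and whose preprocessing time is roughly $m+n^{1+2/\Lambda}$. Section~\ref{subsec:Final} turns it into an oracle with stretch $2k-1$. Until then, the graph is connected and has $N\geq2$ vertices and $M$ edges, all of positive weight.

\subsection{Preprocessing}
Let
\[
q=\lceil N^{1/\Lambda}\rceil,\qquad\omega=\Lambda\lceil1+\ln((\Lambda+1)N)\rceil,\qquad c(i)=\lfloor i/2\rfloor+1,\qquad\Delta_i=\omega q^{c(i)}.
\]
We construct sets $A_0=V,A_1,\ldots,A_\Lambda$, not necessarily nested, whose indices we call \emph{levels}. For all levels $i\leq j$ and all $z\in A_i$, we construct a list $L_{i,j}(z)$ of at most $\Delta_i$ entries. An entry is a pair $(x,D)$, where $x\in A_j$ and the \emph{value} $D$ is the length of some walk from $z$ to $x$. Entries are \emph{offered} to lists by the following rules, for all $i\leq i'\leq j$ for which the objects involved exist.
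\begin{enumerate}
\item[(E)] Let $yy'$ be an edge of weight $w$, in either direction, or let $y=y'$ and $w=0$. Offer $(p_j(y'),\,h_i(y)+w+h_j(y'))$ to $L_{i,j}(p_i(y))$.
\item[(J)] If $(x,D)\in L_{i,i'}(z)$ and $(x',D')\in L_{i,j}(z)$, offer $(x',D+D')$ to $L_{i',j}(x)$.
\item[(P)] If $(x,D)\in L_{i,i'}(z)$ and $(x',D')$ is among the first $\Delta_i$ entries of $L_{i',j}(x)$, offer $(x',D+D')$ to $L_{i,j}(z)$.
\end{enumerate}

The algorithm runs in stages $t=0,\ldots,\Lambda$. If $t\geq1$, the stage begins by choosing $A_t$. For each $j<t$, take the first $\omega q^{t-j}$ entries of every list with second index $j$ that has this many, and hit these sets of vertices using Lemma~\ref{Lem:Hit}. Let $A_t$ be the union of the hitting sets. There are at most $(\Lambda+1)N$ sets for each $j$, so by induction each $j$ contributes at most $|A_j|q^{j-t}/\Lambda\leq Nq^{-t}/\Lambda$ vertices. Hence
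\begin{equation}\label{eq:size}
|A_t|\leq Nq^{-t}.
\end{equation}

The stage then computes $p_t$ and $h_t$ and fills the lists with second index $t$. The offers to these lists are processed in order of value. An offer is accepted, and appended to its list, unless the list is full or already contains the vertex. On accepting an entry, we generate all offers by (J) and (P) that combine it with an entry already present. Their values are at least that of the new entry, so the order is respected. Consequently every list is sorted by value, and at the end:
\begin{equation}\label{eq:closed}
\parbox{0.82\textwidth}{if $(x,D)$ is offered to a list, then either the list contains $x$ with value at most $D$, or it is full and all its values are at most $D$.}
\end{equation}

\begin{Lem}\label{Lem:Cost}
The lists have $O(\Lambda^2\omega Nq)$ entries and can be computed in $O(\Lambda^2M)+Nq^2(\Lambda\log N)^{O(1)}$ time.
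\end{Lem}
\begin{proof}
By~(\ref{eq:size}), $|A_i|\Delta_i\leq\omega Nq$ and $|A_i|\Delta_i^2\leq\omega^2Nq^2$. The first inequality bounds the number of entries. The second shows that (J) and (P) make $O(\Lambda^3\omega^2Nq^2)$ offers. For (P), we find the relevant $z$ by storing with each $x$ the lists that contain it, grouped by their indices. Priority queues and search trees add a logarithmic factor.

Rule (E) makes $O(M+N)$ offers for each pair $(i,j)$. We radix sort them by their two vertices and keep the smallest value for each pair of vertices. By linear-time selection, we then pass on only the $\Delta_i$ smallest offers to each list. The discarded offers still satisfy~(\ref{eq:closed}). The hitting sets and the $\Lambda+1$ runs of Dijkstra's algorithm fit within the stated bound.
\end{proof}

\subsection{Stable levels}
An entry survives in a list if there is no center of much higher level nearby. We now make this precise. Let $a\geq1$ be an integer to be chosen later, and put
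\[
\varphi(j)=\lceil(j+1)^{1/a}\rceil,\qquad\Phi(j)=(j+1)\varphi(j),\qquad\mu=1/(a+1).
\]
Then $\Phi$ is integer-valued, $\Phi(0)=1$, and $\Phi(j+c)-\Phi(j)\geq c\,\varphi(j)$. Since $\Phi(j)\leq2(j+1)^{1+1/a}$, we also have
\begin{equation}\label{eq:mean}
\Phi(i)^{1-\mu}\Phi(j)^\mu\leq2(i+1)\varphi(j).
\end{equation}

For a vertex $y$ and a \emph{rate} $\beta>0$, define
\[
F_\beta(y)=\max_{0\leq j\leq\Lambda}\big(\Phi(j)-\beta h_j(y)\big).
\]
Let $\ell_\beta(y)$ be the smallest maximizing level and let $r_\beta(y)=h_{\ell_\beta(y)}(y)$. A level $j$ with $A_j\neq\emptyset$ is \emph{$\beta$-stable at $y$} if
\[
\beta\,(h_{j'}(y)-h_j(y))\geq\Phi(j')-\Phi(j)\qquad\text{for all levels }j'>j.
\]

\begin{Lem}\label{Lem:Facts}
The following hold for all vertices $y$ and $y'$.
\begin{enumerate}
\item $1\leq F_\beta(y)\leq\Phi(\Lambda)$, $\ |F_\beta(y)-F_\beta(y')|\leq\beta d(y,y')$, and $\beta r_\beta(y)\leq\Phi(\ell_\beta(y))$.
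\item If $\alpha<\beta$, then $\ell_\beta(y)\leq\ell_\alpha(y)$, $\ r_\beta(y)\leq r_\alpha(y)$, and $F_\alpha(y)\geq F_\beta(y)+(\beta-\alpha)r_\beta(y)$.
\item The level $\ell_\beta(y)$ is $\beta$-stable at $y$. If $j$ is $\beta$-stable at $y$, then it is stable at $y$ for all larger rates, and $\Phi(j)\geq F_\beta(y)$.
\item If $j$ is $\alpha$-stable at $y$, $\beta\geq2\alpha$, and $\alpha d(y,y')<1/4$, then $\ell_\beta(y')\leq j$.
\end{enumerate}
\end{Lem}
\begin{proof}
Parts 1 and 3 follow from the definitions, from $h_0=0$, and from $|h_j(y)-h_j(y')|\leq d(y,y')$.

For part 2, let $i=\ell_\beta(y)$ and $j=\ell_\alpha(y)$. Their optimality gives
\[
\alpha(h_j(y)-h_i(y))\leq\Phi(j)-\Phi(i)\leq\beta(h_j(y)-h_i(y)).
\]
So $h_j(y)\geq h_i(y)$, and then $j\geq i$. The last inequality of part 2 follows by using level $i$ in the definition of $F_\alpha(y)$.

For part 4, suppose that $j'=\ell_\beta(y')>j$ and let $\delta=\Phi(j')-\Phi(j)\geq1$. Optimality at $y'$ and stability at $y$ give the contradiction
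\[
\delta\geq\beta(h_{j'}(y')-h_j(y'))\geq\frac\beta\alpha\big(\delta-2\alpha d(y,y')\big)>\delta.\qedhere
\]
\end{proof}

\begin{Lem}\label{Lem:Accept}
Let $j$ be $\alpha$-stable at $y$, let $i\leq i'\leq j$, and suppose that $p_j(y)$ is offered to $L_{i',j}(z)$ with value at most $D=h_j(y)+X$. If
\[
\alpha\,(X+d(y,z))<(i+1)\varphi(j)/2,
\]
then $p_j(y)$ is among the first $\Delta_i$ entries of this list, with value at most $D$.
\end{Lem}
\begin{proof}
Suppose not. By~(\ref{eq:closed}), the list then has $\Delta_i$ initial entries, all of value at most $D$. Let $t=j+c(i)$. If $t>\Lambda$, then $|A_j|\leq q^{\Lambda-j}<\Delta_i$, which is impossible. So $A_t$ contains the vertex of one of these entries, and $h_t(z)\leq D$. But stability and $c(i)\geq(i+1)/2$ give
\[
h_t(z)\geq h_t(y)-d(y,z)\geq h_j(y)+c(i)\varphi(j)/\alpha-d(y,z)>D.\qedhere
\]
\end{proof}

We will use the following special case several times.

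\begin{Lem}\label{Lem:Pair}
Let $i=\ell_\beta(y)$, let $j\geq i$ be $(\beta/8)$-stable at $y'$, and let $\beta d(y,y')\leq1/4$. Suppose that $p_j(y')$ is offered to $L_{i,j}(p_i(y))$ with value at most $h_i(y)+h_j(y')+d(y,y')+Y$, where $\beta Y\leq\Phi(i)$. Then the list contains $p_j(y')$ with at most this value.
\end{Lem}
\begin{proof}
Apply Lemma~\ref{Lem:Accept} at $y'$ with $\alpha=\beta/8$ and $z=p_i(y)$. The left side of its condition is at most
\[
\frac\beta8\big(2h_i(y)+2d(y,y')+Y\big)\leq\frac{\Phi(i)}4+\frac1{16}+\frac{\Phi(i)}8<\frac{\Phi(i)}2\leq\frac{(i+1)\varphi(j)}2.\qedhere
\]
\end{proof}

\subsection{Bounding stretch}
Set
\[
J=2^{11}+\big\lceil2^{12}(a+1)\ln(1+\ln\Phi(\Lambda))\big\rceil,\qquad\eta=2^{-12},\qquad\lambda=\tfrac12\eta\,16^{-2J}.
\]
Fix a shortest path $P$ of length $d$ and identify it with the segment $[0,d]$. For $\xi\in[0,d]$, let $y(\xi)$ be the vertex of $P$ whose position is closest to $\xi$, with ties going to the left. The \emph{ends} of an interval $I=[\xi,\xi']$ are $y(\xi)$ and $y(\xi')$. If $I$ has positive length, define
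\[
\rho(I)=\frac\lambda{|I|},\qquad\err(I)=\frac1{16\lambda}\int_IF_{16^J\rho(I)}(y(\xi))\,d\xi.
\]
If $I$ is a point, let $\err(I)=0$ and regard every level $j$ with $A_j\neq\emptyset$ as $\rho(I)$-stable. The next lemma is the core of the analysis.

\begin{Lem}\label{Lem:Link}
Let $y$ and $y'$ be the ends of an interval $I$, in either order. Let $i\leq j$ be levels that are $\rho(I)$-stable at $y$ and at $y'$, respectively. Then $p_j(y')$ is offered to $L_{i,j}(p_i(y))$ with value at most $h_i(y)+h_j(y')+d(y,y')+\err(I)$.
\end{Lem}
\begin{proof}
If the ends are equal or consecutive on $P$, rule (E) makes the offer. Otherwise the subpath between them has at least two edges, and $I$ contains the midpoints of its first and last edge. Hence $d(y,y')\leq2|I|$. In particular, $|I|$ is at least the minimum edge weight, so we may use induction and assume the lemma for intervals of length at most $|I|/2$.

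Let $y_0$ be the left end of $I$. Write $\rho=\rho(I)$, $\beta_s=16^s\rho$, and $\bar F_s=F_{\beta_s}(y_0)$. Write $\int F_s$ for $\int_IF_{\beta_s}(y(\xi))\,d\xi$, so that $\err(I)=\frac1{16\lambda}\int F_J$. Any two vertices $y(\xi)$ and $y(\xi')$ with $\xi,\xi'\in I$ are within distance $2|I|$ of each other. Thus, for $s\leq2J$,
\begin{equation}\label{eq:flat}
\beta_s\,d(y(\xi),y(\xi'))\leq\eta\quad\text{and}\quad|F_{\beta_s}(y(\xi))-F_{\beta_s}(y(\xi'))|\leq\eta.
\end{equation}

\medskip\noindent\emph{Choosing a scale.}
Let $W_s=\bar F_{s+1}^{1-\mu}\bar F_0^\mu$, and note that $W_s\geq\bar F_{s+1}\geq1$. We claim that some $s\in\{J,\ldots,2J-1\}$ satisfies both
\begin{align}
\textstyle\int F_s-\int F_{s+1}&\leq2^{-11}\big(\textstyle\int F_J-\int F_{2J}\big),\label{eq:a}\\
\bar F_s-\bar F_{s+1}&\leq2^{-11}W_s.\label{eq:b}
\end{align}
The left sides of~(\ref{eq:a}) are non-negative and sum to $\int F_J-\int F_{2J}$. So~(\ref{eq:a}) fails for fewer than $2^{11}$ values of $s$.

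For~(\ref{eq:b}), let $\psi_s=1+\mu\ln(\bar F_0/\bar F_s)$. This sequence is non-decreasing and lies between $1$ and $1+\ln\Phi(\Lambda)$. If~(\ref{eq:b}) fails, then
\[
\ln\frac{\bar F_s}{\bar F_{s+1}}>\ln\big(1+2^{-11}e^{\psi_{s+1}-1}\big)\geq2^{-11}\ln\big(1+e^{\psi_{s+1}-1}\big)\geq2^{-12}\psi_{s+1}.
\]
Here we used the concavity of the logarithm and the inequality $\ln(1+e^z)\geq(1+z)/2$ for $z\geq0$. It follows that $\psi_s<(1-2^{-12}\mu)\psi_{s+1}$, which can happen for at most $2^{12}(a+1)\ln(1+\ln\Phi(\Lambda))$ values of $s$. Fewer than $J$ values fail in total, proving the claim. Fix such an $s$ and write $W=W_s$.

\medskip\noindent\emph{Choosing centers.}
Cut $I$ into $\nu=2\cdot16^{s+1}$ windows of equal length. In the $g$th window, pick a point $\xi_g$ at which $r_{2\beta_s}(y(\xi))$ is at most its average over that window. Let $\xi_0$ and $\xi_{\nu+1}$ be the endpoints of $I$, and let $y_g=y(\xi_g)$ and $I_g=[\xi_g,\xi_{g+1}]$. Then $|I_g|\leq|I|/16^{s+1}$, so $\rho(I_g)\geq\beta_{s+1}$ whenever $I_g$ is not a point.

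Let $j_0$ and $j_{\nu+1}$ be the given levels at $y_0$ and $y_{\nu+1}$. For $1\leq g\leq\nu$, define a fine and a coarse level by
\[
i_g=\ell_{\beta_{s+1}}(y_g),\qquad j_g=\ell_{2\beta_s}(y_g).
\]
The corresponding centers are $z_g=p_{i_g}(y_g)$ for $1\leq g\leq\nu$ and $x_g=p_{j_g}(y_g)$ for $0\leq g\leq\nu+1$. The \emph{radius} of such a center is its distance from $y_g$. For $1\leq g\leq\nu$, both radii are at most $r_g=r_{2\beta_s}(y_g)$. Parts 2 and 4 of Lemma~\ref{Lem:Facts}, together with~(\ref{eq:flat}), give
\begin{equation}\label{eq:order}
i_g\leq j_g\leq\min\{j_0,j_{\nu+1}\}\quad\text{and}\quad i_g\leq j_{g+1}\qquad(1\leq g\leq\nu).
\end{equation}

\medskip\noindent\emph{The total detour.}
Let $Y=\sum_{g=0}^\nu\err(I_g)+4\sum_{g=1}^\nu r_g$. Since $16^J\beta_{s+1}\geq\beta_{2J}$, the first sum is at most $\frac1{16\lambda}\int F_{2J}$. By part 2 of Lemma~\ref{Lem:Facts}, $\beta_sr_{2\beta_s}\leq F_{\beta_s}-F_{\beta_{s+1}}$ at every vertex. The choice of the $\xi_g$ and the identity $\nu/(|I|\beta_s)=32/\lambda$ now give
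\begin{equation}\label{eq:Y}
Y\leq\frac1{16\lambda}\int F_{2J}+\frac{128}\lambda\Big(\int F_s-\int F_{s+1}\Big).
\end{equation}
With~(\ref{eq:a}), this shows that $Y\leq\err(I)$. With~(\ref{eq:flat}) and~(\ref{eq:b}), it shows that
\[
\rho(Y+4|I|)\leq\frac{\bar F_{s+1}+\eta}{16}+128\big(2^{-11}W+2\eta\big)+4\lambda\leq\frac{3W}{16}+\frac\eta{16}+4\lambda<\frac W5.
\]
On the other hand, part 3 of Lemma~\ref{Lem:Facts} and~(\ref{eq:flat}) give $\Phi(i_g)\geq(1-\eta)\bar F_{s+1}$ and $\Phi(j_0),\Phi(j_{\nu+1})\geq(1-\eta)\bar F_0$. By~(\ref{eq:mean}), for $1\leq g\leq\nu$ and $j^*\in\{j_0,j_{\nu+1}\}$,
\begin{equation}\label{eq:room}
\rho(Y+4|I|)<(1-\eta)W/4\leq(i_g+1)\varphi(j^*)/2.
\end{equation}

\medskip\noindent\emph{Local entries.}
Rule (E) offers $x_g$ to $L_{i_g,j_g}(z_g)$ with the sum of the two radii as value. By induction, $x_{g+1}$ is offered to $L_{i_g,j_{g+1}}(z_g)$ for $1\leq g\leq\nu$, and $x_0$ is offered to $L_{i_1,j_0}(z_1)$. Each of these values is at most the sum of the two radii, the distance between the ends of the subinterval, and the error of that subinterval.

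For $1\leq g<\nu$ we have $\beta_{s+1}\err(I_g)\leq(\Phi(i_g)+\eta)/16\leq\Phi(i_g)$, by~(\ref{eq:flat}). Also $2\beta_s=\beta_{s+1}/8$. So Lemma~\ref{Lem:Pair} shows that the lists of $z_g$ contain $x_g$ for $g\leq\nu$, and contain $x_{g+1}$ for $g<\nu$, with at most the values just stated.

\medskip\noindent\emph{Passing $x_0$ along.}
We show that $x_0$ enters the lists with second index $j_0$ of the centers
\[
z_1,\ x_2,\ z_2,\ x_3,\ \ldots,\ x_\nu,\ z_\nu,
\]
one after another. At a center $z\in\{x_g,z_g\}$, its value will be at most $h_{j_0}(y_0)+X$. Here $X$ is the sum of $d(y_0,y_g)$, the errors of $I_0,\ldots,I_{g-1}$, twice the radius of each earlier center in the sequence, and the radius of $z$.

Note that $X+d(y_0,z)\leq4|I|+Y$. By~(\ref{eq:room}) and Lemma~\ref{Lem:Accept}, once $x_0$ is offered to $z$ with such a value, it is among the first $\Delta_{i_g}$ entries of the list. It remains to see that the offers are made. We already have the offer to $z_1$. If $g<\nu$ and the lists of $z_g$ contain $x_0$, then they contain both $x_{g+1}$ and $x_0$, so rule (J) offers $x_0$ to $L_{j_{g+1},j_0}(x_{g+1})$. It lands among the first $\Delta_{i_{g+1}}$ entries. Since $x_{g+1}$ is in a list of $z_{g+1}$, rule (P) then offers $x_0$ to $L_{i_{g+1},j_0}(z_{g+1})$. The levels are ordered as the rules require, by~(\ref{eq:order}), and the values add up as claimed.

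Finally, (\ref{eq:room}) and Lemma~\ref{Lem:Accept}, applied at $y_{\nu+1}$, show in the same way that the offer of $x_{\nu+1}$ to $z_\nu$ leaves an entry. So $z_\nu$ holds both $x_0$ and $x_{\nu+1}$. Rule (J) makes the offer asked for in the lemma, with value at most
\[
h_{j_0}(y_0)+h_{j_{\nu+1}}(y_{\nu+1})+d(y_0,y_{\nu+1})+Y.
\]
As $Y\leq\err(I)$, the proof is complete.
\end{proof}

\subsection{Answering a distance query}
Let $u\neq v$ and $d=d(u,v)$. The \emph{probe at rate $\rho$} takes $i=\ell_\rho(u)$ and $j=\ell_{\rho/16}(u)$ and looks for $p_j(v)$ in $L_{i,j}(p_i(u))$. If it finds an entry with value $D$, it returns $h_i(u)+D+h_j(v)$.

\begin{Lem}\label{Lem:Probe}
If $\rho\leq\lambda/d$, the probe at rate $\rho$ succeeds and returns at most $35\Phi(\Lambda)/\rho$.
\end{Lem}
\begin{proof}
We have $i\leq j$. For $j'>j$, stability at $u$ gives
\[
\frac\rho8\big(h_{j'}(v)-h_j(v)\big)\geq2\big(\Phi(j')-\Phi(j)\big)-\frac{\rho d}4\geq\Phi(j')-\Phi(j),
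\]
so $j$ is $(\rho/8)$-stable at $v$. Thus Lemma~\ref{Lem:Link} applies to $I=[0,d]$ on a shortest path from $u$ to $v$. Since $F_\rho\leq\Phi(i)+\lambda$ along this path, $\rho\err(I)\leq\Phi(i)/8$, and Lemma~\ref{Lem:Pair} shows that the entry is present. Using $h_j(v)\leq h_j(u)+d$ and part 1 of Lemma~\ref{Lem:Facts}, the result is at most
\[
2h_i(u)+2h_j(u)+3d+\err(I)\leq(2+32+3\lambda+1/8)\,\Phi(\Lambda)/\rho.\qedhere
\]
\end{proof}

The level $\ell_\rho(u)$ is monotone in $\rho$ and can be read off the upper envelope of $\Lambda+1$ lines. So in $O(\Lambda^2)$ time per vertex $u$ we can compute rates $\infty=\rho_0>\rho_1>\cdots>\rho_T=0$, with $T\leq2\Lambda+1$, such that the pair $(i,j)$ is constant on each interval $(\rho_b,\rho_{b-1})$. We store these rates and pairs along with all $p_j(u)$ and $h_j(u)$.

Say that an index $b$ \emph{passes} if its probe succeeds with a result $R$ satisfying $R\rho_b\leq35\Phi(\Lambda)$. By Lemma~\ref{Lem:Probe}, $b$ passes whenever $\rho_b<\lambda/d$; in particular, $T$ passes. A binary search finds in $O(\log\Lambda)$ time an index $b$ that passes and for which $b=1$ or $b-1$ fails. We return its result $R$.

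In either case $\rho_{b-1}\geq\lambda/d$. If also $\rho_b\geq\lambda/d$, then $R\leq35\Phi(\Lambda)d/\lambda$ because $b$ passes. Otherwise the same bound follows from Lemma~\ref{Lem:Probe} by letting $\rho$ increase to $\lambda/d$. So the stretch is at most
\[
35\Phi(\Lambda)/\lambda=\Lambda^{1+1/a}\,2^{O(a\log\log\Lambda)}.
\]
Choosing $a=\lceil\sqrt{\log\Lambda/\log\log\Lambda}\,\rceil$ and recalling Lemma~\ref{Lem:Cost}, we obtain the following.

\begin{Lem}\label{Lem:Core}
For $\Lambda\geq4$, an oracle with stretch $\sigma(\Lambda)=\Lambda\cdot2^{O(\sqrt{\log\Lambda\log\log\Lambda})}$, size $N^{1+1/\Lambda}(\Lambda\log N)^{O(1)}$, and query time $O(\log\Lambda)$ can be built deterministically in $O(\Lambda^2M)+N^{1+2/\Lambda}(\Lambda\log N)^{O(1)}$ time.
\end{Lem}

\subsection{Optimal stretch and size}\label{subsec:Final}
We return to $G$ and to $4\leq k\leq\log n$. Let $\Lambda\geq4$ be the largest integer with $10\sigma(\Lambda)+2\leq2k-1$. If there is none, then $k$ is bounded by a constant, and Lemma~\ref{Lem:RTZ} alone proves the theorem below. Otherwise $\Lambda\leq k$ and $k/\Lambda=2^{O(\sqrt{\log k\log\log k})}$.

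Let $K=\lceil n^{1/\Lambda}\log^Cn\rceil$ for a sufficiently large constant $C$. We find the $K$ nearest vertices of every vertex in $O(m)+\tilde O(nK^2)$ time, by running truncated Dijkstra searches that scan only the $K$ lightest edges of each vertex. Join each vertex to its $K$ nearest vertices by edges of exact length. On the resulting graph, build the oracle of Lemma~\ref{Lem:RTZ} with $A=V$ and $\kappa=k$. This is our first oracle. If $K\geq n$, it handles all pairs and we are done.

Otherwise let $S$ hit the $n$ sets of nearest vertices, so that $|S|\leq(1+\ln n)n/K$. Write $p=p_S$ and $h=h_S$. The ball $B(y)=\{y':d(y,y')<h(y)\}$ is contained in the set of the $K$ nearest vertices of $y$.

Form a graph $G'$ on $S$ as follows, omitting loops. For each edge $yy'$ of $G$, join $p(y)$ and $p(y')$ with weight $h(y)+w(y,y')+h(y')$. For each $y\in V$ and $y'\in B(y)$, join $p(y)$ and $p(y')$ with weight $h(y)+d(y,y')+h(y')$. Then $G'$ has at most $m+nK$ edges. The next lemma is from~\cite{ASZ}; we include the short proof.

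\begin{Lem}\label{Lem:Subemulator}
For all $u,v\in V$, $\ d_{G'}(p(u),p(v))\leq8d(u,v)+2h(v)$.
\end{Lem}
\begin{proof}
Follow a shortest path to $v$, starting at $z=u$. If $v=z$ or $v\in B(z)$, finish with at most one edge of $G'$, of weight at most $h(z)+d(z,v)+h(v)\leq2d(z,v)+2h(v)$.

Otherwise let $z''$ be the first vertex after $z$ with $L=d(z,z'')\geq h(z)$, and let $z'$ be its predecessor. Then $z'=z$ or $z'\in B(z)$, and $h(z'),h(z'')\leq2L$. So $G'$ connects $p(z)$ to $p(z'')$ through $p(z')$ with length at most $L+h(z)+2h(z')+h(z'')\leq8L$. Continue from $z''$.
\end{proof}

Our second oracle is that of Lemma~\ref{Lem:Core} for $G'$; it is not needed if $|S|=1$. By the choice of $K$, its size is $O(n)$. To answer a query, we ask the first oracle about $u$ and $v$. We also ask the second about $p(u)$ and $p(v)$ and add $h(u)+h(v)$. We return the smaller estimate.

If $v\in B(u)$ or $u\in B(v)$, the first estimate has stretch $2k-1$. Otherwise $h(u),h(v)\leq d(u,v)$, and by Lemma~\ref{Lem:Subemulator} the second has stretch at most $2+10\sigma(\Lambda)\leq2k-1$.

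The total preprocessing time is $O(k^2m)+\tilde O(n^{1+2/\Lambda})$. The logarithmic factors can be absorbed by enlarging the constant in the function $\gamma$ below. Indeed, if $k\leq\sqrt{\log n}$, then $n^{1/k}\geq2^{\sqrt{\log n}}$. If $\sqrt{\log n}<k\leq\log n$, then $n^{\gamma(k)/k}\geq2^{\gamma(k)}$, which exceeds any fixed power of $\log n$ for large $n$. This proves our main result.

\begin{theorem}\label{Thm:Main}
There is a function $\gamma(k)=2^{O(\sqrt{\log k\log\log k})}$ with the following property. For every undirected graph with $n$ vertices, $m$ edges, and non-negative edge weights, and every integer $k$ with $4\leq k\leq\log n$, a $(2k-1)$-approximate distance oracle of size $O(kn^{1+1/k})$ and query time $O(\log k)$ can be built deterministically in $O(k^2m+n^{1+\gamma(k)/k})$ time.
\end{theorem}

\section{Concluding Remarks}\label{sec:Concl}
We have shown that oracles with the Thorup-Zwick tradeoff can be built deterministically in time near-linear in $m$, up to an additive term $n^{1+k^{-1+o(1)}}$. We have also improved the explicit exponents for small and moderate $k$.

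The bound one would like is $\tilde O(m+n^{1+1/k})$ for every $k$. We have neither proved nor refuted it, and our deterministic exponent falls short of $O(1/k)$ by the factor $\gamma(k)$. The loss comes from condition~(\ref{eq:b}). The argument needs a scale at which $F$ grows slowly, and we can only guarantee one among $J$ consecutive scales, where $J$ grows with $k$. A way to pass entries along a path at scales where $F$ grows quickly would remove this loss. It would also be interesting to reduce the factor $k^2$ on $m$, and to reach the constant query time and $O(n^{1+1/k})$ size of~\cite{Chechik15} within the same preprocessing time.

\begin{thebibliography}{99}
\bibitem{ASZ} A. Andoni, C. Stein, and P. Zhong. Parallel approximate undirected shortest paths via low hop emulators. STOC 2020. arXiv:1911.01956.
\bibitem{BK} S. Baswana and T. Kavitha. Faster algorithms for all-pairs approximate shortest paths in undirected graphs. SIAM J. Comput. 39(7), 2010.
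\bibitem{BS} S. Baswana and S. Sen. A simple and linear time randomized algorithm for computing sparse spanners in weighted graphs. Random Struct. Algorithms 30(4), 2007.
\bibitem{Chechik14} S. Chechik. Approximate distance oracles with constant query time. STOC 2014.
\bibitem{Chechik15} S. Chechik. Approximate distance oracles with improved bounds. STOC 2015.
\bibitem{DJVW} M. Dalirrooyfard, C. Jin, V. Vassilevska Williams, and N. Wein. Approximation algorithms and hardness for $n$-pairs shortest paths and all-nodes shortest cycles. FOCS 2022. arXiv:2204.03076.
\bibitem{Erdos} P. Erd\H{o}s. Extremal problems in graph theory. In Theory of Graphs and its Applications (Smolenice, 1963), 1964.
\bibitem{HMP} T. Hagerup, P. B. Miltersen, and R. Pagh. Deterministic dictionaries. J. Algorithms 41(1), 2001.
\bibitem{KR} A. Kadria and L. Roditty. Faster algorithms for $(2k-1)$-stretch distance oracles. ICALP 2026. arXiv:2507.06721.
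\bibitem{KRV} A. Kadria, L. Roditty, and V. Vassilevska Williams. Improved approximation algorithms for $n$-pairs shortest paths. arXiv:2607.02443, 2026.
\bibitem{MPX} G. L. Miller, R. Peng, and S. C. Xu. Parallel graph decompositions using random shifts. SPAA 2013.
\bibitem{RTZ} L. Roditty, M. Thorup, and U. Zwick. Deterministic constructions of approximate distance oracles and spanners. ICALP 2005.
\bibitem{TZ} M. Thorup and U. Zwick. Approximate distance oracles. J. ACM 52(1), 2005.
\bibitem{WN12} C. Wulff-Nilsen. Approximate distance oracles with improved preprocessing time. SODA 2012. arXiv:1109.4156.
\bibitem{WN13} C. Wulff-Nilsen. Approximate distance oracles with improved query time. SODA 2013. arXiv:1202.2336.
\bibitem{Yan} S. Yan. Lossless derandomization for undirected single-source shortest paths and approximate distance oracles. arXiv:2510.12598, 2025.
\end{thebibliography}

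\end{document}
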